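\documentclass[11pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm,parskip}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Ent}{\mathrm{Ent}}

\begin{document}

\title{Chaining along a tree of samples and the sample complexity of constraint satisfaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We develop a form of chaining along a tree in which the nodes are finite samples and the costs of the generations form a telescoping sum. We apply it to the optimum of a constraint satisfaction problem restricted to $k$ random variables, and obtain a deviation inequality in the Bernstein-Orlicz norm without logarithmic factors in $k$. For fixed arity and alphabet, the sample complexity of Max-CSP, and in particular of Max-Cut, is thus of order $\epsilon^{-2}$. The earlier bounds have exponent $4$. The rate $k^{-1/4}$ in the sampling lemma for the cut norm becomes $k^{-1/2}$. Finally, for fixed arity, satisfiability over an alphabet of size $q$ can be tested with order $\epsilon^{-1}\log^2 q$ variables. We show that this is sharp in both $\epsilon$ and $q$ when $\epsilon\le c_0q^{-1/2}$.
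\end{abstract}

\section{Introduction}\label{intro}

We present a version of chaining along a tree whose bound does not grow with the depth of the tree. It starts from the method of \citet{GL13}, where labels of decreasing size are attached to the generations of a tree, adaptive truncation decides in which generation a summand is treated, and the outcome is expressed in the Bernstein-Orlicz norm. In our tree, a node is a finite sample from the measure that indexes the process. The logarithm of the size of a generation is replaced by a conditional mutual information, and the weighted sum of these informations telescopes.

We use the method for a problem that goes back to \citet{GGR98}. Consider constraints on $r$-tuples of variables, each variable taking one of $q$ values. Draw $k$ variables at random and solve the problem that they induce. How large must $k$ be for the answer to be close to that of the full problem? For an additive error $\epsilon$, the best upper bounds we know of are of order $\epsilon^{-4}$, while the lower bound is $\epsilon^{-2}$. For detecting that a fraction $\epsilon$ of the constraints must be violated, they are of order $q/\epsilon$ times logarithmic factors, while the lower bound is $1/\epsilon$. We close both gaps. If $\mu$ is the optimal fraction of violated constraints, we show that the sampling error is at most of order $\sqrt{\mu/k}+1/k$ for fixed $q$ and $r$. We also show that for detection the correct dependence on the alphabet is $\log^2 q$.

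Section \ref{tools} recalls the Bernstein-Orlicz norm and two Gaussian inequalities. The tree is introduced in Section \ref{tree}, and in Section \ref{minimum} we chain the minimum of finitely many means along it. In these three sections each new statement is followed by its proof. Section \ref{csp} has the main results and the comparison with earlier work. Their proofs are in Sections \ref{proofs} and \ref{lower}.

\section{The Bernstein-Orlicz norm and two Gaussian inequalities}\label{tools}

Throughout, $C$ is an absolute constant whose value may change from place to place, $|\cdot|$ is the Euclidean norm, $[q]:=\{1,\ldots,q\}$ and $x_+:=\max(x,0)$. We write $\xi_1,\xi_2,\ldots$ for independent uniform random signs.

\begin{definition}[\citealp{GL13}]
For $L>0$ let
$$\Psi_L(z):=\exp\Bigl[\Bigl(\frac{\sqrt{1+2Lz}-1}{L}\Bigr)^2\Bigr]-1,\quad z\ge0 .$$
The Bernstein-Orlicz norm of $Z$ is $\|Z\|_{\Psi_L}:=\inf\{u>0:\ \EE\Psi_L(|Z|/u)\le1\}$.
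\end{definition}

\begin{lemma}[\citealp{GL13}, Lemma 2]\label{orlicz}
If $\PP(|Z|\ge\tau[\sqrt t+Lt/2])\le2e^{-t}$ for all $t>0$, then $\|Z\|_{\Psi_{\sqrt3L}}\le\sqrt3\tau$.
\end{lemma}

We need the Sudakov-Fernique inequality with shifts, and the dual form of Talagrand's transportation inequality.

\begin{theorem}[\citealp{Vit00}]\label{vitale}
Let $(Y_j)$ and $(Y'_j)$ be finite centered Gaussian families with $\EE(Y_i-Y_j)^2\le\EE(Y'_i-Y'_j)^2$ for all $i,j$. Then $\EE\max_j(Y_j+m_j)\le\EE\max_j(Y'_j+m_j)$ for all real numbers $m_j$.
\end{theorem}

\begin{theorem}[\citealp{BG99}]\label{bobkov}
Let $\gamma$ be a standard Gaussian vector in $\R^k$, let $f$ be Lipschitz, and put $Qf(u):=\inf_y\{f(y)+|u-y|^2/2\}$. Then $\EE\exp[Qf(\gamma)]\le\exp[\EE f(\gamma)]$.
\end{theorem}

Sums with a negative linear drift, as in the next lemma, are a variant of the offset processes of \citet{LRS15}. Put $\kappa:=\sqrt{\pi/2}$.

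\begin{lemma}\label{offset}
Let ${\cal T}\subset[0,1]^k$ be finite and $c>0$. Then
$$\log\EE\exp\Bigl[\frac c2\max_{x\in{\cal T}}\sum_{i=1}^k(\xi_i-c)x_i\Bigr]\le\frac c2\,\EE\max_{x\in{\cal T}}\sum_{i=1}^k\Bigl(\kappa\gamma_i-\frac c2\Bigr)x_i .$$
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{offset}]
Take $\xi_i={\rm sign}(\gamma_i)$, so that $\EE[\kappa\gamma_i\mid\xi]=\xi_i$. By Jensen's inequality, the left hand side does not decrease when $\xi_i$ is replaced by $\kappa\gamma_i$. Let $f(y):=(c/2)\max_x\sum_i(\kappa y_i-c/2)x_i$. Completing the square gives, for each $x\in{\cal T}$,
$$Qf(u)\ge\frac c2\sum_i\Bigl(\kappa u_i-\frac c2\Bigr)x_i-\frac{c^2\kappa^2}{8}|x|^2\ge\frac c2\sum_i(\kappa u_i-c)x_i ,$$
because $\kappa^2\le2$ and $|x|^2\le\sum_ix_i$. Now apply Theorem \ref{bobkov}.
\end{proof}

\section{Chaining along a tree of samples}\label{tree}

In the tree bound of \citet{GL13}, generation $G_s$ contributes a sub-exponential term proportional to the size of its labels times $\log(1+|G_s|)$. For us the labels have size $2^{-s}$ and the generations have entropy of order $2^s$. Every generation would then contribute the same amount, and the result would contain a logarithm. Theorem \ref{telescope} avoids this.

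Its ingredients have precedents. Approximating a mean by a short sample is Maurey's empirical method \citep{Pis81}. Mutual information was used to bound adaptively selected sums by \citet{RZ16}, and was combined with chaining by \citet{AAV18}. Telescoping conditional entropies is the device behind the pinning lemmas of \citet{Mon08} and \citet{RT12}. Entropy also drives the recent restricted isometry bound of \citet{BIK26}.

Let ${\cal Z}$ be a finite set, let ${\cal P}$ be the set of probability measures on ${\cal Z}$, and let $K$ be a positive integer.

\begin{definition}
The tree of samples has generations $G_s:={\cal Z}^{K2^s}$, $s=0,1,\ldots$. The parent of a word is its first half. Under $\PP_\rho$, with $\rho\in{\cal P}$, the letters $\zeta_1,\zeta_2,\ldots$ are independent with law $\rho$. They determine the random branch $\zeta^s:=(\zeta_1,\ldots,\zeta_{K2^s})\in G_s$, $s\ge0$.
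\end{definition}

\begin{definition}
A class ${\cal R}\subset{\cal P}$ has size at most $H$ if there is a $\rho_0\in{\cal P}$ with $\rho\le e^H\rho_0$ for all $\rho\in{\cal R}$.
\end{definition}

\begin{theorem}\label{telescope}
Let ${\cal R}$ be a finite class of size at most $H$. For $s=0,\ldots,S$, let $F_s:G_s\to\R^{d_s}$ be arbitrary labels, and let $\gamma_s\in\R^{d_s}$ be independent standard Gaussian vectors. Then for all $\lambda>0$,
\begin{equation}\label{treebound}
\EE\max_{\rho\in{\cal R}}\sum_{s=0}^S2^{-s}\Bigl[\langle\gamma_s,\EE_\rho F_s(\zeta^s)\rangle-\frac{\EE_\rho|F_s(\zeta^s)|^2}{2\lambda}\Bigr]\le\lambda KH .
\end{equation}
\end{theorem}

\begin{proof}[\bf Proof of Theorem \ref{telescope}]
Write $\Gamma_s:=(\gamma_0,\ldots,\gamma_s)$, with $\Gamma_{-1}$ trivial. Let $\hat\rho$ be the maximizer, ties being broken in a fixed order. Given $\Gamma_S$, draw the letters independently from $\hat\rho$. The left hand side of (\ref{treebound}) is then $\sum_s2^{-s}\EE Y_s$, where
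$$Y_s:=\langle\gamma_s,F_s(\zeta^s)\rangle-|F_s(\zeta^s)|^2/(2\lambda).$$

Given $\Gamma_{s-1}$, the vector $\gamma_s$ is still standard Gaussian. So $\exp[Y_s/\lambda]$ has mean one under the product of the conditional laws of $\gamma_s$ and $\zeta^s$. With $\Ent$ denoting Shannon entropy, the Gibbs variational inequality gives
$$\EE Y_s\le\lambda I(\gamma_s;\zeta^s\mid\Gamma_{s-1})=\lambda\bigl[\Ent(\zeta^s\mid\Gamma_{s-1})-\Ent(\zeta^s\mid\Gamma_s)\bigr].$$
Given $\Gamma_s$, both halves of $\zeta^{s+1}$ have the same law. Hence $\Ent(\zeta^{s+1}\mid\Gamma_s)\le2\,\Ent(\zeta^s\mid\Gamma_s)$. In terms of $e_s:=2^{-s}\Ent(\zeta^s\mid\Gamma_{s-1})$, we obtain
$$2^{-s}\EE Y_s\le\lambda(e_s-e_{s+1}),\quad s=0,\ldots,S.$$

Let $\bar\rho:=\EE\hat\rho$. By subadditivity, $e_0\le K\Ent(\bar\rho)$. Given $\Gamma_S$ the letters are independent, so $e_{S+1}=K\,\EE\,\Ent(\hat\rho)$. Writing KL for relative entropy, we conclude that
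$$e_0-e_{S+1}\le K\,\EE\,{\rm KL}(\hat\rho\,\|\,\bar\rho)\le K\,\EE\,{\rm KL}(\hat\rho\,\|\,\rho_0)\le KH .\qedhere$$
\end{proof}

\begin{remark}
Maximizing each generation separately gives $(S+1)\lambda KH$. The gain comes from the fact that the same $\rho$ must serve all generations.
\end{remark}

To apply Theorem \ref{telescope} to a function $\chi$ of $\rho$, we do not need to write $\chi$ as a sum of labels. It is enough that the labels dominate its increments. From now on $F_s$ is short for $F_s(\zeta^s)$.

\begin{definition}
A $(K,B)$ tree chain for $\chi:{\cal P}\to[0,1]$ is a sequence of labels $F_s:G_s\to\R^d$, $s\ge0$, with the following two properties.
\begin{itemize}
\item[(a)] For all $\rho,\rho'\in{\cal P}$ there is an $s$ with $|\chi(\rho)-\chi(\rho')|\le2^{-s}|\EE_\rho F_s-\EE_{\rho'}F_s|$.
\item[(b)] For all $\rho\in{\cal P}$ we have $\sum_{s\ge0}2^{-s}\EE_\rho|F_s|^2\le B\chi(\rho)$.
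\end{itemize}
\end{definition}

\begin{theorem}\label{chain}
Suppose that each of $\chi_1,\ldots,\chi_k$ has a $(K,B)$ tree chain, and that ${\cal R}$ has size at most $H$. Then for all $c>0$,
$$\EE\exp\Bigl[\frac c2\sup_{\rho\in{\cal R}}\sum_{i=1}^k(\xi_i-c)\chi_i(\rho)\Bigr]\le\exp[BKH].$$
\end{theorem}

\begin{proof}[\bf Proof of Theorem \ref{chain}]
The signs take finitely many values, so we may assume that ${\cal R}$ is finite. Choose $S$ such that (a) holds with some $s\le S$ for every $i$ and every pair in ${\cal R}$. Let $F_s$ be the concatenation of the $k$ labels of generation $s$. Then
$$\sum_i\bigl(\chi_i(\rho)-\chi_i(\rho')\bigr)^2\le\sum_{s=0}^S4^{-s}|\EE_\rho F_s-\EE_{\rho'}F_s|^2 .$$
Let $\gamma'_1,\ldots,\gamma'_k$ be independent standard Gaussian variables. Theorem \ref{vitale} gives
$$\EE\max_\rho\sum_i\Bigl(\gamma'_i-\frac c{2\kappa}\Bigr)\chi_i(\rho)\le\EE\max_\rho\Bigl[\sum_{s=0}^S2^{-s}\langle\gamma_s,\EE_\rho F_s\rangle-\frac c{2\kappa}\sum_i\chi_i(\rho)\Bigr].$$
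By (b), and Theorem \ref{telescope} with $\lambda=\kappa B/c$, the right hand side is at most $\kappa BKH/c$. Lemma \ref{offset} now bounds the logarithm of the exponential moment by $\kappa^2BKH/2\le BKH$.
\end{proof}

\section{Tree chains for the minimum of finitely many means}\label{minimum}

Let $q\ge2$, let $w_1,\ldots,w_q:{\cal Z}\to[0,1]$, and put
$$\phi(\rho):=\min_{a\in[q]}\int w_a\,d\rho .$$
We use a form of the adaptive truncation of \citet{Oss87} and \citet{GL13}: the label of generation $s$ is set to zero unless the sample indicates that $\phi$ is at least $2^{-s}$. Fix an integer $K_0\ge2$ and define
$$T_s:=\frac1{K_0}\min_{a\in[q]}\sum_{l=1}^{K_02^s}w_a(\zeta_l),\qquad\eta:=\sqrt{\frac{\log(q+1)}{K_0}} .$$
If $\phi(\rho)>0$, let $s(\rho)$ be the positive integer $s$ with $2\le2^s\phi(\rho)<4$.

\begin{lemma}\label{truncation}
For all $\rho\in{\cal P}$,
\begin{equation}\label{gate}
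\sum_{s\ge0}2^{-s}\PP_\rho(T_s\ge1)\le6\phi(\rho).
\end{equation}
If $\phi(\rho)>0$, $s=s(\rho)$ and $x=2^s\phi(\rho)$, then
\begin{equation}\label{deficit}
\EE_\rho(x-T_s)_+\le\eta x,\qquad\PP_\rho(T_s<1)\le2\eta .
\end{equation}
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{truncation}]
Write $\phi=\phi(\rho)$, $x=2^s\phi$ and $N_a:=\sum_{l\le K_02^s}w_a(\zeta_l)$. Let $a$ attain the minimum in $\phi$. On the event $T_s\ge1$ we have $N_a\ge K_0$, and hence
$$\sum_{l\ne l'}w_a(\zeta_l)w_a(\zeta_{l'})\ge N_a^2-N_a\ge K_0(K_0-1).$$
The left hand side has mean at most $(K_0x)^2$. Therefore $\PP_\rho(T_s\ge1)\le\min(1,2x^2)$. In (\ref{gate}), the terms with $x\le1$ thus sum to at most $4\phi$, and the others to at most $2\phi$.

For every $a$ and $u>0$,
$$\EE_\rho e^{-uw_a(\zeta_1)}\le1-(1-e^{-u})\phi\le\exp[-(u-u^2/2)\phi].$$
So $\EE_\rho\exp[u(K_0x-N_a)]\le\exp[K_0xu^2/2]$. By Jensen's inequality,
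$$\exp\bigl[uK_0\,\EE_\rho(x-T_s)_+\bigr]\le(q+1)\exp[K_0xu^2/2].$$
Optimizing over $u$ gives $\EE_\rho(x-T_s)_+\le\eta\sqrt{2x}$. For $x\ge2$ this is at most $\eta x$, and $T_s<1$ implies $x-T_s\ge x/2$. Markov's inequality completes the proof.
\end{proof}

\begin{lemma}\label{exact}
The function $\phi$ has a $(K,B)$ tree chain with $K=\lceil16\log(q+1)\rceil+1$ and $B=6\cdot46^2(q+1)$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{exact}]
Take $K_0=K-1$, so that $\eta\le1/4$. The last $2^s$ letters of $\zeta^s$ are not used in $T_s$. Let $U_{s,a}$ be the product of $1-w_a(\zeta_l)/8$ over these letters, and put
$$F_s:=46\cdot1\{T_s\ge1\}\,(1,U_{s,1},\ldots,U_{s,q}).$$
Property (b) follows from (\ref{gate}).

For (a), suppose that $\phi:=\phi(\rho)>\phi':=\phi(\rho')$. Let $s=s(\rho)$, and let $a$ attain the minimum for $\rho'$. Write $p=\PP_\rho(T_s\ge1)$ and $u=\EE_\rho U_{s,a}$, and define $p'$, $u'$ in the same way for $\rho'$. By (\ref{deficit}), $p\ge1/2$. Since $2^s\phi<4$,
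$$u'-u\ge(1-\phi'/8)^{2^s}-(1-\phi/8)^{2^s}\ge\frac{2^s}8(1-\phi/8)^{2^s-1}(\phi-\phi')\ge\frac{2^s}{16}(\phi-\phi').$$
By independence, $46p$ and $46pu$ are two coordinates of $\EE_\rho F_s$, and similarly for $\rho'$. Therefore
$$\frac{2^s}{32}(\phi-\phi')\le p(u'-u)=(p'u'-pu)+(p-p')u'\le\frac{\sqrt2}{46}|\EE_\rho F_s-\EE_{\rho'}F_s| .$$
As $32\sqrt2\le46$, this is (a).
\end{proof}

The factor $q$ in $B$ disappears if a small relative error is allowed.

\begin{lemma}\label{approx}
Let $0<c\le1/2$. There is a function $\chi$ with $(1-c)\phi\le\chi\le\phi$ that has a $(K,192)$ tree chain with $K=\lceil4c^{-2}\log(q+1)\rceil$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{approx}]
Take $K_0=K$, so that $2\eta\le c$. Put
$$F_s:=\min(T_s,4)\,1\{T_s\ge1\},\qquad\chi(\rho):=\max_{s\ge0}2^{-s}\EE_\rho F_s .$$
The maximum is attained because $0\le F_s\le4$. Property (a) holds for the $s$ that attains the larger of $\chi(\rho)$ and $\chi(\rho')$. From $\EE_\rho T_s\le2^s\phi(\rho)$ we get $\chi\le\phi$. If $\phi(\rho)>0$, $s=s(\rho)$ and $x=2^s\phi(\rho)$, then $F_s\ge x-2(x-T_s)_+$, as one checks separately for $T_s\ge1$ and $T_s<1$. So (\ref{deficit}) gives $\chi\ge(1-c)\phi$. Finally, by (\ref{gate}), $\sum_s2^{-s}\EE_\rho F_s^2\le96\phi(\rho)\le192\chi(\rho)$.
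\end{proof}

\section{Application to constraint satisfaction}\label{csp}

Let $q\ge2$ and $r\ge2$, and let $\Omega$ be a set of $n$ variables. An instance of arity $r$ is a cost function
$$W(v_1,a_1;\ldots;v_r,a_r)\in[0,1],$$
defined for distinct $v_1,\ldots,v_r\in\Omega$ and values $a_1,\ldots,a_r\in[q]$. For $J\subset\Omega$ with at least $r$ elements and $\sigma:J\to[q]$, let $\cost_J(\sigma)$ be the average of $W(v_1,\sigma(v_1);\ldots;v_r,\sigma(v_r))$ over all $r$-tuples of distinct elements of $J$. Put
$$\opt(J):=\min_\sigma\cost_J(\sigma),\qquad\mu:=\opt(\Omega).$$
From now on, $J$ is a uniformly random subset of size $k$, where $r\le k\le n$.

Maximization problems are included by passing to $1-W$. For a graph, take $r=2$ and $W(u,a;v,b)=1\{uv\text{ is an edge},\ a=b\}$. Then $\mu\binom n2$ is the number of edges that must be deleted to make the graph $q$-colorable. The choice $q=2$ gives the distance to bipartiteness. The cost $1-1\{uv\text{ is an edge},\ a\ne b\}$ gives Max-Cut.

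We first recall what is known about additive errors. \citet{GGR98} showed that the maximum cut can be estimated from a sample of size polynomial in $1/\epsilon$. For Boolean constraints of fixed arity, \citet{AFKK03} proved that $k=O(\epsilon^{-4}\log(1/\epsilon))$ suffices for $|\opt(J)-\mu|\le\epsilon$. \citet{RV07} removed the logarithm for $r=2$, and \citet{MS08} obtained the exponent $4$ by a greedy argument. The dependence on $q$ can be made polylogarithmic at the price of a power of $1/\epsilon$ \citep{BHHS11}. The counterpart in the theory of graph limits is the first sampling lemma: the cut norm of a bounded kernel changes by $O(k^{-1/4})$ under sampling, with probability tending to one. See \citet{BCLSV08} and Lemma 10.6 in \citet{Lov12}.

A second line of work asks how large $k$ must be for $\mu\ge\epsilon$ to imply $\opt(J)>0$ with probability $2/3$. \citet{AK02} proved that bipartiteness requires order $1/\epsilon$ vertices, and that this suffices up to logarithmic factors. General constraints were treated by \citet{AS03} and \citet{Soh12}. The best bounds that we know of are due to \citet{BS23,BS24}. Up to logarithmic factors, which include powers of $\log(1/\epsilon)$, they are $q/\epsilon$ for colorability and $qr^3/\epsilon$ in general. Between the two lines lies tolerant testing, where $\mu\le\epsilon_1$ is to be distinguished from $\mu\ge\epsilon_2$. For bipartiteness and $\epsilon_2/\epsilon_1=2+\Omega(1)$, \citet{GMRS22} use $\epsilon_1^{-3}$ edge queries up to logarithms.

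Our first result covers all these questions at once.

\begin{theorem}\label{relative}
Let $0<\delta\le1$ and $A(\delta):=r\min(q,r^2/\delta^2)\log^2q$. Then for all $t>0$,
\begin{align}
\PP\Bigl(\opt(J)\le(1-\delta)\mu-\frac{Cr^2(A(\delta)+t)}{\delta k}\Bigr)&\le e^{-t},\label{low}\\
\PP\Bigl(\opt(J)\ge(1+\delta)\mu+\frac{Cr^2(1+t)}{\delta k}\Bigr)&\le e^{-t}.\label{up}
\end{align}
\end{theorem}

Optimizing over $\delta$ leads to a deviation inequality. As in \citet{GL13}, the complexity, here the size of the alphabet, appears only in the shift. If $\mu=0$ then $\opt(J)=0$, so we leave out this case.

\begin{theorem}\label{bernstein}
Let $\mu>0$ and $D:=r^3q\log^2q$. Define
$${\bf E}:=C\Bigl[\sqrt{\frac{\mu D}k}+\frac Dk\Bigr],\qquad\tau:=Cr\sqrt{\frac\mu k},\qquad L:=\frac{2r}{\sqrt{\mu k}} .$$
Then for all $t>0$,
$$\PP\Bigl(|\opt(J)-\mu|\ge{\bf E}+\tau\Bigl[\sqrt t+\frac{Lt}2\Bigr]\Bigr)\le2e^{-t}.$$
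Moreover, $\bigl\|\bigl(|\opt(J)-\mu|-{\bf E}\bigr)_+\bigr\|_{\Psi_{\sqrt3L}}\le\sqrt3\tau$.
\end{theorem}

\begin{corollary}\label{complexity}
Each of the following holds with probability at least $2/3$.
\begin{itemize}
\item[(i)] If $k\ge CD/\epsilon^2$ with $0<\epsilon\le1$, then $|\opt(J)-\mu|\le\epsilon$.
\item[(ii)] If $k\ge CD\epsilon_2/(\epsilon_2-\epsilon_1)^2$ with $0\le\epsilon_1<\epsilon_2\le1$, then $\opt(J)$ is below $(\epsilon_1+\epsilon_2)/2$ when $\mu\le\epsilon_1$, and above it when $\mu\ge\epsilon_2$.
\item[(iii)] If $\mu\ge\epsilon>0$ and $k\ge Cr^3\min(q,r^2)\,\epsilon^{-1}\log^2q$, then $\opt(J)\ge\mu/4$.
\end{itemize}
\end{corollary}

In particular, $q$-colorability can be tested with $O(\epsilon^{-1}\log^2q)$ vertices. Bipartiteness can be tested with $O(1/\epsilon)$ vertices, hence with $O(\epsilon^{-2})$ non-adaptive edge queries, and this remains true for tolerant testing with any fixed ratio $\epsilon_2/\epsilon_1>1$. These two orders match the lower bounds of \citet{AK02} and \citet{BT04}.

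\begin{remark}
A standard example shows that the dependence on $\epsilon$, $\epsilon_1$ and $\epsilon_2$ is optimal. Take a large complete tripartite graph with proportions $p$, $(1-p)/2$, $(1-p)/2$, where $p\le1/3$, and let $q=2$. The cost is affine in the color proportions within each part, so $\mu=p(1-p)+o(1)$. The sample reveals no more than the part of each sampled vertex. Distinguishing $p_1$ from $p_2>p_1$ by such data takes order $p_2/(p_2-p_1)^2$ observations. Hence, for $\epsilon_2\le1/5$, no procedure based on the induced subgraph improves the order in (ii). The choices $\epsilon_2=1/5$ and $\epsilon_1=0$ give the orders in (i) and (iii). The example extends to all $q$ and $r$ by duplicating values and ignoring arguments.
\end{remark}

For a symmetric measurable $U:[0,1]^2\to[-1,1]$, let $\|U\|_\square:=\sup_{I,I'}|\int_{I\times I'}U|$. With $Y_1,Y_2,\ldots$ independent and uniform on $[0,1]$, put
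$$\|U_k\|_\square:=\frac1{k^2}\max_{I,I'\subset[k]}\Bigl|\sum_{i\in I,\,j\in I',\,i\ne j}U(Y_i,Y_j)\Bigr| .$$

\begin{corollary}\label{cutnorm}
For all $k\ge2$ and $t>0$,
$$\PP\Bigl(\bigl|\|U_k\|_\square-\|U\|_\square\bigr|\ge C\sqrt{(1+t)/k}\Bigr)\le4e^{-t}.$$
\end{corollary}

The kernel $U(x,y)=xy$ shows that this rate cannot be improved. Our last result says that the factor $\log^2q$ in Corollary \ref{complexity}(iii) is needed.

\begin{theorem}\label{sharp}
There are absolute constants $c_0>0$ and $q_0$ with the following property. For all $q\ge q_0$, $r\ge2$ and $0<\epsilon\le c_0q^{-1/2}$, there are instances with arbitrarily large $n$ and $\mu\ge\epsilon$ such that
$$\PP(\opt(J)=0)\ge2/3\quad\text{whenever }r\le k\le c_0\,\epsilon^{-1}\log^2q .$$
\end{theorem}

\begin{remark}
We do not claim optimality for the powers of $r$, or for the factor $q$ in Theorem \ref{bernstein}. The instances in Theorem \ref{sharp} are not coloring problems, so for colorability the exact power of $\log q$ is left open.
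\end{remark}

\section{Proofs for Section \ref{csp}}\label{proofs}

We may assume that $W$ is symmetric in its $r$ arguments $(v_l,a_l)$, since symmetrizing does not change any $\cost_J$. We extend $W$ by zero to tuples in which a variable is repeated. For measures $\nu_1,\ldots,\nu_r$ on $\Omega\times[q]$, write $W(\nu_1,\ldots,\nu_r)$ for the integral of $W$ against their product.

Let $P$ be the uniform law on $\Omega$, let $X_1,\ldots,X_k$ be independent with law $P$, and let $P_k$ be their empirical measure. For $\sigma\in[q]^k$, let $\nu_\sigma$ be the empirical measure of the pairs $(X_i,\sigma_i)$, and put
$$M:=\min_{\sigma\in[q]^k}W(\nu_\sigma,\ldots,\nu_\sigma).$$

Take ${\cal Z}:=(\Omega\times[q])^{r-1}$. For $v\in\Omega$ and $\rho\in{\cal P}$, define
$$\phi_v(\rho):=\min_{a\in[q]}\int W(v,a;z)\,d\rho(z).$$
Each $\phi_v$ is of the form studied in Section \ref{minimum}. We write $P\phi(\rho)$ and $P_k\phi(\rho)$ for the means over $v$. For a finite measure $Q$ on $\Omega$, let
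$${\cal R}(Q):=\{\rho\in{\cal P}:\ \rho\le(Q\otimes\#)^{\otimes(r-1)}\},$$
where $\#$ is counting measure on $[q]$. This class has size at most $(r-1)\log(qQ(\Omega))$.

\subsection{Three auxiliary lemmas}

The first lemma extends an assignment from the sample to all variables. Giving each variable its cheapest value against a sample is a classical idea \citep{GGR98,MS08}. Here the cheapest value is taken against a mixture of the sample and the extension itself, which makes the comparison exact.

\begin{lemma}\label{extension}
For $0<\theta\le1$,
$$\theta^r\mu\le M+\frac{r^2}k+r\Bigl(\sup_{\rho\in{\cal R}(P+P_k)}\bigl[\theta P\phi(\rho)-P_k\phi(\rho)\bigr]\Bigr)_+ .$$
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{extension}]
Let $\nu=\nu_\sigma$ attain $M$. A randomized assignment $f$ gives each $v\in\Omega$ a probability vector $f(v,\cdot)$ on $[q]$. Let $\nu_f$ be the measure with masses $f(v,a)/n$. Let $m_l(f)$ be the value of $W$ at $l$ copies of $\nu_f$ and $r-l$ copies of $\nu$. Then $m_0=M$. Drawing the values of the variables independently from $f$ shows that
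$$m_r(f)\ge\beta\mu,\qquad\beta:=\frac{n(n-1)\cdots(n-r+1)}{n^r}\ge1-\frac{r^2}k .$$

Choose $f$ to minimize the polynomial $\sum_{l=1}^r\theta^{l-1}m_l(f)/l$ over the compact set of randomized assignments. Put $R:=\sum_{l=1}^r\theta^{l-1}\le r$ and
$$\rho:=\frac1R\sum_{l=1}^r\theta^{l-1}\,\nu_f^{\otimes(l-1)}\otimes\nu^{\otimes(r-l)},\qquad h(v,a):=\int W(v,a;z)\,d\rho(z).$$
Since $\nu_f\le P\otimes\#$ and $\nu\le P_k\otimes\#$, we have $\rho\in{\cal R}(P+P_k)$.

By the symmetry of $W$, the partial derivative of the polynomial with respect to $f(v,a)$ is $Rh(v,a)/n$. So each $f(v,\cdot)$ is concentrated on the minimizers of $h(v,\cdot)$. It follows that
$$R\,P\phi(\rho)=R\int h\,d\nu_f=\sum_{l=1}^r\theta^{l-1}m_l,\qquad R\,P_k\phi(\rho)\le R\int h\,d\nu=\sum_{l=1}^r\theta^{l-1}m_{l-1}.$$
Multiply the first relation by $\theta$ and subtract the second. This gives
$$\theta^rm_r-m_0\le R\,[\theta P\phi(\rho)-P_k\phi(\rho)].\qedhere$$
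\end{proof}

The class ${\cal R}(P+P_k)$ depends on the sample. We enlarge it to a class that is symmetric in the sample and an independent copy. This device is known in learning theory, see for example \citet{FGKLMS19}.

\begin{lemma}\label{symmetrization}
Let $0<c<1/3$. Suppose that for each $v\in\Omega$ there is a function $\chi_v$ with a $(K,B)$ tree chain and $(1-c)\phi_v\le\chi_v\le\phi_v$. Let $H:=(r-1)\log(3q)$ and
$$\Delta:=\sup_{\rho\in{\cal R}(P+P_k)}\bigl[(1-3c)P\phi(\rho)-P_k\phi(\rho)\bigr].$$
Then $\EE\exp[ck\Delta_+/4]\le\exp[1+BKH]$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{symmetrization}]
As $(1+c)(1-3c)\le(1-c)^2$, we have $(1+c)\Delta\le\Delta'$, where
$$\Delta':=\sup_{\rho\in{\cal R}(P+P_k)}\bigl[(1-c)P\chi(\rho)-(1+c)P_k\chi(\rho)\bigr].$$
Let $X'_1,\ldots,X'_k$ be an independent copy of the sample, with empirical measure $P'_k$. The class ${\cal R}:={\cal R}(P+P_k+P'_k)$ contains ${\cal R}(P+P_k)$ and has size at most $H$. By Jensen's inequality,
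$$\EE\exp[ck\Delta'/4]\le\EE\exp\Bigl[\frac c4\sup_{\rho\in{\cal R}}\sum_{i=1}^k\bigl\{(1-c)\chi_{X'_i}(\rho)-(1+c)\chi_{X_i}(\rho)\bigr\}\Bigr].$$
Exchanging $X_i$ and $X'_i$ changes neither ${\cal R}$ nor the joint law. The right hand side therefore equals
$$\EE\exp\Bigl[\frac c4\sup_{\rho\in{\cal R}}\sum_{i=1}^k\bigl\{(\xi_i-c)\chi_{X'_i}(\rho)+(-\xi_i-c)\chi_{X_i}(\rho)\bigr\}\Bigr].$$
Condition on both samples and split the supremum in two. The Cauchy-Schwarz inequality and Theorem \ref{chain} bound the result by $\exp[BKH]$. To finish, use $\Delta_+\le\Delta'_+$ and $e^{x_+}\le1+e^x$.
\end{proof}

The third lemma passes to sampling without replacement. Let $\beta$ be as in the proof of Lemma \ref{extension}.

\begin{lemma}\label{coupling}
One can couple $J$ and $X_1,\ldots,X_k$ so that all $X_i$ lie in $J$ and the following holds. For distinct $i_1,\ldots,i_r$ and any $\sigma:J\to[q]$ depending only on $J$,
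\begin{equation}\label{conditional}
\EE\bigl[W(X_{i_1},\sigma(X_{i_1});\ldots;X_{i_r},\sigma(X_{i_r}))\mid J\bigr]=\beta\,\cost_J(\sigma).
\end{equation}
In particular, $\EE[M\mid J]\le\opt(J)$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{coupling}]
Obtain $J$ from $\{X_1,\ldots,X_k\}$ by adding uniformly chosen variables until there are $k$. The joint law is invariant under permutations of $\Omega$. Hence $J$ is uniform. Moreover, given $J$, the variables $X_{i_1},\ldots,X_{i_r}$ are distinct with probability $\beta$, and on that event they form a uniform tuple of distinct elements of $J$. This proves (\ref{conditional}). For the last claim, take $\sigma$ optimal for $J$, and recall that tuples with a repeated variable cost nothing.
\end{proof}

\subsection{Proof of Theorems \ref{relative} and \ref{bernstein}}

\begin{proof}[\bf Proof of Theorem \ref{relative}]
Take $c:=\delta/(3r)$ and $\theta:=1-3c$, so that $\theta^r\ge1-\delta$. Lemma \ref{extension} gives
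$$(1-\delta)\mu-r^2/k-M\le r\Delta_+ .$$
The hypothesis of Lemma \ref{symmetrization} holds with $BK\le Cq\log q$ by Lemma \ref{exact}, and with $BK\le Cr^2\delta^{-2}\log q$ by Lemma \ref{approx}. With the better choice, $1+BKH\le CA(\delta)$. Hence
$$\EE\exp\Bigl[\frac{\delta k}{12r^2}\Bigl((1-\delta)\mu-\frac{r^2}k-M\Bigr)\Bigr]\le\exp[CA(\delta)].$$
By Lemma \ref{coupling} and Jensen's inequality given $J$, this remains true with $M$ replaced by $\opt(J)$. Markov's inequality yields (\ref{low}).

For (\ref{up}), let $\sigma$ be optimal for $\Omega$. Form $b:=\lfloor k/r\rfloor\ge k/(2r)$ disjoint $r$-tuples from $X_1,\ldots,X_k$, and let $Z$ be their average cost under $\sigma$. The $b$ costs are independent, lie in $[0,1]$ and have mean at most $\mu$. So
$$\EE\exp[\delta bZ]\le\exp[b\mu(e^\delta-1)]\le\exp[\delta b(1+\delta)\mu].$$
By (\ref{conditional}), $\opt(J)\le\cost_J(\sigma)\le\EE[Z\mid J]+r^2/k$. Apply Jensen's and Markov's inequalities as before.
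\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{bernstein}]
We have $r^2A(\delta)\le D$ for every $\delta$. Put $u:=(D+r^2t)/k$ and $\delta:=\min(1,\sqrt{u/\mu})$. By Theorem \ref{relative}, with probability at least $1-2e^{-t}$,
$$|\opt(J)-\mu|<\delta\mu+Cu/\delta\le(C+1)(\sqrt{\mu u}+u).$$
After adjusting $C$, the right hand side is at most ${\bf E}+\tau[\sqrt t+Lt/2]$. The bound in norm follows from Lemma \ref{orlicz}.
\end{proof}

\subsection{Proof of the corollaries}

\begin{proof}[\bf Proof of Corollary \ref{complexity}]
Apply Theorem \ref{relative} with $t=2$. Take $\delta=\epsilon/2$ for (i), $\delta=(\epsilon_2-\epsilon_1)/(4\epsilon_2)$ for (ii), and $\delta=1/2$ for (iii).
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cutnorm}]
We may assume that $1+t\le k$, since both norms lie in $[0,1]$. Condition on $Y_1,\ldots,Y_n$. On $\Omega=[n]$, with values $(b,b')\in\{0,1\}^2$, consider the two instances
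$$W^\pm\bigl(i,(b_i,b'_i);j,(b_j,b'_j)\bigr):=\bigl(1\mp U(Y_i,Y_j)b_ib'_j\bigr)/2 .$$
The cut norm of the submatrix indexed by $J$ equals $(1-1/k)\max_\pm(1-2\,\opt^\pm(J))$, and the same formula holds for $\Omega$ with $n$ in place of $k$. Theorem \ref{bernstein} shows that this cut norm is within $C\sqrt{(1+t)/k}$ of $\|U_n\|_\square$, with probability at least $1-4e^{-t}$. Unconditionally it has the law of $\|U_k\|_\square$. As $n\to\infty$, $\|U_n\|_\square\to\|U\|_\square$ in probability, by the first sampling lemma quoted in Section \ref{csp}.
\end{proof}

\section{Proof of Theorem \ref{sharp}}\label{lower}

Two thirds or more of the variables will be forced to encode a linear map, and each remaining variable will forbid one point of its graph. The first part uses self-correction in the style of \citet{BLR93}. The second moment argument in the last step adapts the one of \citet{BLLMR23} for random Walsh matrices.

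It suffices to treat $r=2$, as a cost function may ignore its other arguments. Let $m$ be the largest even integer with $4^m\le q$, and let $E:=\mathbb F_2^m$ with the usual scalar product. The alphabet is $E\times E$, and any further values are copies of one fixed value. Choose a rational $p$ with $432\cdot2^m\epsilon\le p\le500\cdot2^m\epsilon$. For $c_0$ small, $p\le1/3$.

\paragraph{The instance.}
Split $\Omega$ into groups $\Omega_1,\Omega_2,\Omega_3$ with proportions $(1-p)/2$, $(1-p)/2$, $p$. Each variable has a type, and within each group all types are equally frequent.
\begin{itemize}
\item A variable $v\in\Omega_1$ has a type $x_v\in E$. Let $y_v$ be the first component of its value.
\item A variable in $\Omega_2$ has a type $\alpha\in E$. It proposes the pair $(\alpha,\alpha')$, where $\alpha'$ is the first component of its value.
\item A variable in $\Omega_3$ has a type $(x,y)\in E\times E$. It proposes its value $(\alpha,\alpha')$, which is called invalid if $\alpha\cdot y=\alpha'\cdot x$.
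\end{itemize}
An ordered pair $(u,v)\in(\Omega_2\cup\Omega_3)\times\Omega_1$ has cost one if $u$ has an invalid value, or if its proposal has $\alpha\cdot y_v\ne\alpha'\cdot x_v$. All other costs are zero.

\paragraph{Every assignment costs at least $\epsilon$.}
Fix an assignment. Let $e(\alpha,\alpha')$ be the proportion of $v\in\Omega_1$ with $\alpha\cdot y_v\ne\alpha'\cdot x_v$. The function $e$ is subadditive on $E\times E$, and $e(0,\alpha')=1/2$ for $\alpha'\ne0$.

If a proportion at least $1/48$ of $\Omega_2\times\Omega_1$ has cost one, the total cost is at least $1/432\ge\epsilon$. Otherwise, more than half of the variables in $\Omega_2$ have a proposal with $e<1/24$. So more than half of all $\alpha\in E$ admit an $\alpha'$ with $e(\alpha,\alpha')<1/24$. Every element of $E$ is a sum of two of these $\alpha$. Hence there is a map $g:E\to E$ with $e(\alpha,g(\alpha))<1/12$ for all $\alpha$. Then
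$$e\bigl(0,\,g(\alpha_1)+g(\alpha_2)+g(\alpha_1+\alpha_2)\bigr)<1/4\quad\text{for all }\alpha_1,\alpha_2,$$
which forces $g$ to be additive. Write $g(\alpha)=\Lambda^{\sf T}\alpha$ for an $m\times m$ matrix $\Lambda$.

A proportion $2^{-m}$ of the variables in $\Omega_3$ have a type of the form $(x,\Lambda x)$. If such a variable has a valid value $(\alpha,\alpha')$, then $\alpha'\ne\Lambda^{\sf T}\alpha$, and so $e(\alpha,\alpha')\ge1/2-1/12>1/3$. Whether its value is valid or not, it thus has cost one with at least a third of $\Omega_1$. The total cost is at least $p2^{-m}/9\ge\epsilon$.

\paragraph{The sample is satisfiable.}
Suppose that some matrix $\Lambda$ has $y\ne\Lambda x$ for the types $(x,y)$ of all variables in $J\cap\Omega_3$. On $\Omega_1$, set $y_v=\Lambda x_v$. On $\Omega_2$, propose $(\alpha,\Lambda^{\sf T}\alpha)$. On $J\cap\Omega_3$, propose $(\alpha,\Lambda^{\sf T}\alpha)$ with $\alpha$ chosen such that $\alpha\cdot(y+\Lambda x)=1$. This assignment has cost zero on $J$.

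For $c_0$ small, $\EE|J\cap\Omega_3|=kp\le m^22^m/400$. So $|J\cap\Omega_3|\le N:=\lfloor m^22^m/40\rfloor$ with probability at least $0.9$. As $n\to\infty$, the sampled types become independent and uniform. It therefore suffices to show that, for $N$ independent uniform pairs $(x_i,y_i)$, the number $Z$ of matrices with $y_i\ne\Lambda x_i$ for all $i$ is positive with probability tending to one as $m\to\infty$.

A fixed matrix avoids one pair with probability $1-2^{-m}$. If $\Lambda-\Lambda'$ has rank $\ell$, both matrices avoid it with probability
$$1-2\cdot2^{-m}+2^{-m-\ell}\le(1-2^{-m})^2(1+4\cdot2^{-m-\ell}).$$
Let $\ell$ now be the rank of a uniform random matrix. If $\ell\le m/2$, some $m/2$ rows span all the others, so $\PP(\ell\le m/2)\le2^{m-m^2/4}$. Consequently,
$$\frac{\EE Z^2}{(\EE Z)^2}\le\EE\exp\Bigl[\frac{m^22^{-\ell}}{10}\Bigr]\le\exp\Bigl[\frac{m^22^{-m/2}}{10}\Bigr]+2^{m-m^2/4}e^{m^2/10}.$$
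The right hand side tends to one, because $(\log2)/4>1/10$. Since $\PP(Z>0)\ge(\EE Z)^2/\EE Z^2$, the theorem follows for $q_0$ large enough. \qed

\end{document}
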